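\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\bbz}{\mathbb{Z}}
\newcommand{\bbq}{\mathbb{Q}}
\newcommand{\bbf}{\mathbb{F}}
\newcommand{\calc}{\mathcal{C}}
\newcommand{\calt}{\mathcal{T}}
\newcommand{\cala}{\mathcal{A}}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\Bl}{\operatorname{Bl}}
\newcommand{\cs}{\mathbin{\#}}
\newcommand{\CP}{\mathbb{C}P^2}
\newcommand{\CPb}{\overline{\mathbb{C}P}{}^2}

\title{Primary Parts of the Group of Topologically Slice Knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Write $\calt$ for the topologically slice subgroup of the smooth knot concordance group, and $\Delta$ for the subgroup represented by knots of Alexander polynomial one. To each irreducible polynomial $\lambda$ with $\lambda(1)=\pm1$, Cha associated two \textit{primary parts} of $\calt/\Delta$. We show that both have infinite rank for every such $\lambda$. This includes polynomials for which all prime-power branched covers are homology spheres. We also show that topologically slice knots can lie arbitrarily far from $\Delta$ in the smooth cobordism distance. The obstruction comes from Furuta's $10/8$ inequality, applied to metabelian covers of large degree.
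\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Freedman's work gives a purely algebraic criterion for a knot to bound a locally flat disk in the $4$-ball: it is enough that its Alexander polynomial be $1$~\cite{FQ}. Gauge theory shows that many such knots bound no smooth disk. For a long time they supplied most of what was known about the local difference between the two categories in dimension four. One may ask how much of that difference they account for, and what the other Alexander polynomials contribute. We show here that every irreducible polynomial which can divide an Alexander polynomial makes an infinite contribution of its own. We also show that knots of polynomial one fail to account for the difference even up to an error of bounded genus.

To state the results, let $\calc$ be the smooth concordance group. We write $-K$ for the reversed mirror image of $K$, $\Delta_K$ for its Alexander polynomial and $g_4(K)$ for its smooth four-genus. Let $\calt<\calc$ consist of the classes of topologically slice knots, and let $\Delta<\calt$ consist of the classes of knots with $\Delta_K=1$. Hedden, Livingston and Ruberman proved that $\calt/\Delta$ has infinite rank~\cite{HLR}. Cochran and Horn gave a shorter proof, with examples lying in the term $\calt_0$ of the bipolar filtration~\cite{CH}, and Hedden, Kim and Livingston found $2$-torsion in $\calt/\Delta$~\cite{HKL}.

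In~\cite{Cha21}, Cha studied $\calt/\Delta$ one polynomial at a time. Let $\lambda\in\bbz[t^{\pm1}]$ be irreducible and put $\lambda^*(t)=\lambda(t^{-1})$. There are two subgroups of $\calt$ containing $\Delta$:
\begin{itemize}
\item $\calt_\lambda$, represented by the topologically slice knots for which $\Delta_K$ is, up to a unit, a product of powers of $\lambda$ and $\lambda^*$;
\item $\calt^\lambda$, represented by the topologically slice knots for which $\Delta_K$ is not divisible by $\lambda$.
\end{itemize}
The groups $\calt_\lambda/\Delta$ and $\calt/\calt^\lambda$ are the left and right \textit{primary parts} of $\calt/\Delta$ at $\lambda$. Both vanish unless $\lambda(1)=\pm1$. Cha proved that they have infinite rank for one particular infinite family of polynomials; see also~\cite{KKK}. To our knowledge it has remained open whether they are even nonzero for every $\lambda$ with $\lambda(1)=\pm1$. Our main result settles this.

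\begin{thm}\label{thm:primary}
For every irreducible $\lambda\in\bbz[t^{\pm1}]$ with $\lambda(1)=\pm1$, the image of $\calt_\lambda/\Delta\to\calt/\calt^\lambda$ has infinite rank. Hence both primary parts at $\lambda$ have infinite rank.
\end{thm}

\noindent The arguments cited above separate a knot from $\Delta$ by comparing correction terms in different $\mathrm{spin}^c$ structures on a prime-power branched cover (compare the discussion in~\cite[Section 1]{KP}). No such comparison can prove Theorem~\ref{thm:primary}. If $\lambda$ is the cyclotomic polynomial $\Phi_{30}$, for instance, then every prime-power branched cover of a knot with Alexander polynomial $\lambda^k$ is a homology sphere~\cite{Liv02}.

Our examples follow the plan of Cochran and Horn~\cite{CH}. They tie a topologically slice knot into a band of a Seifert surface, which leaves the Seifert matrix and the topological concordance class unchanged. They then detect it smoothly in a cover, using homology to which an Alexander polynomial one summand contributes nothing. We begin with an arbitrary knot $R$ and tie a knot $J_i$ of Alexander polynomial one into all of its bands, obtaining a knot $K_i$. In place of the double branched cover we use metabelian covers of large degree, and in place of correction terms we use the $10/8$ inequality. This inequality tolerates an indefinite intersection form, so it also bounds the genus. We obtain the following stronger statement.

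\begin{thm}\label{thm:genus}
Let $R$ be a knot and let $\lambda$ be an irreducible factor of $\Delta_R$. There are knots $K_1,K_2,\dots$, each topologically concordant to $R$ and sharing a Seifert matrix with $R$, such that
\[ g_4\bigl(n(K_j\cs -K_i)\cs A\bigr)\ \geq\ n/2 \]
whenever $i\neq j$, $n\geq1$, and $A$ is a knot with $\lambda\nmid\Delta_A$. Consequently:
\begin{itemize}
\item the knots $K_i\cs -R$ generate a subgroup of infinite rank in $\calt/\calt^\lambda$; and
\item for each $g$ there is a topologically slice knot which has no smooth cobordism of genus less than $g$ to any knot of Alexander polynomial one.
\end{itemize}
\end{thm}

We know of no earlier proof of the second point, even for $g=2$. The first is a smooth counterpart of theorems of Livingston~\cite{Liv02} and T.~Kim~\cite{Kim}, which produce infinitely many topological concordance classes with a given Seifert form of nontrivial Alexander polynomial. We do not address torsion in the primary parts, or their analogues for the graded quotients of the bipolar filtration.

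Several ingredients are adapted from earlier work. The use of many summands to force characters to extend over a surface exterior is due to Gilmer~\cite{Gil}. The cobordisms and the choice of coefficients are modeled on the $L^2$-signature arguments of Cochran--Orr--Teichner~\cite{COT03,COT04}, Cha~\cite{Cha08,Cha14} and Cha--Miller--Powell~\cite{CMP}. Cha and Kim combined such signatures with correction terms, and asked how other smooth techniques might be coupled with the fundamental group~\cite{CK}. The $10/8$ inequality was used to obstruct sliceness of topologically slice knots by Donald and Vafaee~\cite{DV}; see also~\cite{MMP,KMT}. Blowing down a characteristic sphere goes back to Kervaire and Milnor~\cite{KM}, and the seminorm in Section~\ref{sec:proof} is a variant of Livingston's stable four-genus~\cite{Liv10}.

Manifolds are smooth, compact and oriented, but need not be connected. Betti numbers are rational unless a field is indicated. We put $\Lambda=\bbz[t^{\pm1}]$, and write $E_K$ for the exterior of $K$, $M_K$ for the zero surgery, and $\cala(K)=H_1(M_K;\Lambda)$ for the Alexander module.

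\section{The knots $R(J)$ and their companions}\label{sec:knots}

This section describes the examples and explains why they are topologically concordant to $R$.

Put a Seifert surface for $R$ in disk-band form, with $r$ bands, and let $\eta_1,\dots,\eta_r$ be small circles linking the bands. These circles form a trivial link, have linking number zero with $R$, and generate $\cala(R)$. Given a knot $J$, replace a tubular neighborhood of each $\eta_s$ by a copy of $E_J$, so that the meridian and longitude of $J$ are glued to the longitude and meridian of $\eta_s$ respectively. The resulting manifold is $S^3$, and we call the image of $R$ in it $R(J)$.

The effect is to tie $J$ into every band without changing the Seifert matrix. Thus $\cala(R(J))\cong\cala(R)$, and this module is generated by the meridians of the $r$ copies of $E_J$. We continue to call these curves $\eta_1,\dots,\eta_r$. Satellite operations respect topological concordance, so Freedman's theorem shows that $R(J)$ is topologically concordant to $R$ if $\Delta_J=1$.

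We now construct the knots $J$ that we will use. Fix an odd prime $p$ and an integer $k\geq1$, and put $q=pk+1$. In $S^3=\mathbb{R}^3\cup\{\infty\}$, let $O$ be the $z$-axis together with $\infty$. Let $\alpha'$ be the closure about $O$ of the positive $q$-strand braid $\sigma_1\sigma_2\cdots\sigma_{q-1}$, placed in the half-space $z>0$. Let $\alpha''$ be a vertical translate of $\alpha'$ lying in the half-space $z<0$, with its orientation reversed. Join $\alpha'$ to $\alpha''$ by an orientation-compatible band which misses $O$ and meets the plane $z=0$ in a single arc. Call the result $\alpha$.

The curve $\alpha$ is a connected sum of two unknots, so it is unknotted, and $\lk(\alpha,O)=q-q=0$. Let $I_k$ be the image of $O$ in the $3$-sphere obtained by $+1$ surgery on $\alpha$.

\begin{lem}\label{lem:companion}
Some knot $J$ with $\Delta_J=1$ differs from $I_k$ by at most one crossing change.
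\end{lem}

\begin{proof}
A null-homologous twist on a knot is a $\pm1$ surgery on an unknotted curve having linking number zero with it. Ince~\cite{Ince}, building on work of Borodzik and Friedl~\cite{BF}, proved that the least number of null-homologous twists needed to reach a knot of Alexander polynomial one equals the least number of crossing changes needed to do so. One such twist turns $I_k$ into the unknot.
\end{proof}

\section{Spin fillings of cyclic covers}\label{sec:spin}

Here we introduce the quantity which will play the role of the correction terms, and show that it is large for the knots of Lemma~\ref{lem:companion}.

Define the \textit{excess} of a $4$-manifold $Z$ to be
\[ \ex(Z)=\tfrac54|\sigma(Z)|-b_2(Z). \]
Furuta's theorem for indefinite forms, together with Donaldson's for definite ones, gives the following.

\begin{thm}[\cite{Fur,Don}]\label{thm:furuta}
Every closed smooth spin $4$-manifold has $\ex\leq0$.
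\end{thm}

If two $4$-manifolds are glued along a union $Y$ of boundary components, then their signatures add, and the Mayer--Vietoris sequence gives
\begin{equation}\label{eq:MV}
b_2(Z_1\cup_YZ_2)\leq b_2(Z_1)+b_2(Z_2)+b_1(Y)
\end{equation}
over any field. Suppose that spin $4$-manifolds $Z$ and $U$ have the same spin boundary $Y$. Applying Theorem~\ref{thm:furuta} to $Z\cup_Y-U$ and using $|\sigma(U)|\leq b_2(U)$, we find that
\begin{equation}\label{eq:excess}
\ex(Z)\leq\tfrac94\,b_2(U)+b_1(Y).
\end{equation}

We always give $M_K$ its \textit{standard} spin structure, which agrees on $E_K$ with that of $S^3$. It extends over the trace of the zero surgery. Of the two spin structures on $M_K$, it is the only one which extends over a $2$-handle attached along a zero-framed meridian.

Spin structures pull back to covering spaces. They also pull back to cyclic branched covers of odd degree, because an odd cover of the bounding spin circle is again bounding. Let $M_K^p$ denote the $p$-fold cyclic cover of $M_K$, and $\Sigma_p(K)$ the $p$-fold cyclic cover of $S^3$ branched along $K$, each with the pulled-back spin structure. Since $p$ is prime, $\Sigma_p(K)$ is a rational homology sphere. Zero surgery on the branch curve gives a spin cobordism from $\Sigma_p(K)$ to $M_K^p$ with $b_2=1$. In particular $b_1(M^p_K)=1$.

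\begin{lem}\label{lem:filling}
Let $J$ be as in Lemma~\ref{lem:companion}. Then $M_J^p$ bounds a spin $4$-manifold $Z$ with
\[ \ex(Z)\geq\frac{k(p^2-9)}{2}-7p. \]
\end{lem}

For a fixed prime $p\geq5$, the lemma therefore provides knots of Alexander polynomial one for which the excess is as large as we like.

\begin{proof}
The branched cover $\Sigma_p(O)$ is $S^3$. Since $\lk(\alpha,O)=0$, the preimage of $\alpha$ is a $p$-component link $\widetilde\alpha$, and $\Sigma_p(I_k)$ is obtained by surgery on $\widetilde\alpha$ with the lifted framings. Let $Z_0$ be the trace of this surgery, so that $b_2(Z_0)=p$. Let $\xi\in H_2(Z_0)$ be the sum of the classes of the $2$-handles. A framing curve of one component of $\widetilde\alpha$ has total linking number $1$ with $\widetilde\alpha$, as one sees by lifting a disk bounded by $\alpha$. Hence each row of the linking matrix sums to $1$, and $\xi^2=p$.

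Let $\mathfrak{s}$ be the spin structure of $\Sigma_p(I_k)$. A component of a surgery diagram belongs to the characteristic sublink of a spin structure exactly when the structure fails to extend over a $2$-handle attached along the zero-framed meridian of that component~\cite[Section 5.7]{GS}. The curve $\alpha$ has this property downstairs, because its framing is odd. The covering map carries the framed meridians of $\widetilde\alpha$ diffeomorphically to that of $\alpha$, so the characteristic sublink of $\mathfrak{s}$ is all of $\widetilde\alpha$. In other words, $\xi$ is dual mod $2$ to the obstruction $w_2(Z_0,\mathfrak{s})$ to extending $\mathfrak{s}$ over $Z_0$.

The preimages of $\alpha'$ and $\alpha''$ form a split union of two copies of the positive torus knot $T_{q,p}=T_{p,pk+1}$. The link $\widetilde\alpha$ is obtained by joining these two knots with $p$ bands. Now $T_{p,pk+1}$ arises from the unknot $T_{p,1}$ by $k$ positive full twists on $p$ parallel strands. It therefore bounds a disk in $B^4\cs k\CPb$ whose class is $p$ times the sum of the standard generators.

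Two such disks, the $p$ bands and the cores of the $p$ handles form a closed connected oriented surface $F\subset Z_0\cs 2k\CPb$. Its Euler characteristic is $2-p+p=2$, so it is a sphere. We have $F\cdot F=p-2kp^2$. Since $p$ is odd, $F$ is dual mod $2$ to $w_2(Z_0\cs2k\CPb,\mathfrak{s})$.

Add $u=2kp^2-p-1$ copies of $\CP$ and tube $F$ to a line in each. This produces a sphere of square $-1$ which is still dual to the relative class $w_2$. Blowing it down gives a spin manifold $Z_1$ with spin boundary $\Sigma_p(I_k)$, and
\begin{align*}
b_2(Z_1)&=p+2k+u-1=2k(p^2+1)-2,\\
\sigma(Z_1)&=\sigma(Z_0)-2k+u+1\geq 2k(p^2-1)-2p.
\end{align*}
Thus $\ex(Z_1)\geq k(p^2-9)/2-5p/2$.

A crossing change is realized by two band moves, so $I_k$ and $J$ are joined by a cobordism in $S^3\times[0,1]$ with at most two saddles and no other critical points. Its $p$-fold branched cover is a spin cobordism from $\Sigma_p(I_k)$ to $\Sigma_p(J)$, built from at most $2(p-1)$ two-handles. Let $Z$ be the union of $Z_1$, this cobordism, and the cobordism from $\Sigma_p(J)$ to $M_J^p$. The gluing takes place along rational homology spheres, so passing from $Z_1$ to $Z$ changes each of $b_2$ and $\sigma$ by at most $2p-1$. Therefore $\ex(Z)\geq\ex(Z_1)-\frac94(2p-1)$, which gives the stated bound.
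\end{proof}

\section{Proof of Theorems~\ref{thm:primary} and~\ref{thm:genus}}\label{sec:proof}

Fix $R$, its disk-band surface, and an irreducible factor $\lambda$ of $\Delta_R$. Choose a prime $p\geq5$ which does not divide the leading coefficient of $\Delta_R$. The polynomial $\Delta_R$ is symmetric and annihilates $\cala(R)$, so $\cala(R)\otimes\bbz_{(p)}$ is finitely generated over $\bbz_{(p)}$. Put $d=\dim_{\bbf_p}\cala(R)/p\cala(R)$.

We need one more object depending only on $R$ and $p$. Let $\pi=\pi_1(M_R)$, and let $\Gamma_R$ be the quotient of $\pi$ by its second derived subgroup and the $p$th powers of the elements of $[\pi,\pi]$. This is an extension of $\bbz$ by the finite group $\cala(R)/p\cala(R)$, so $H_3(\Gamma_R;\bbq)=0$. The spin bordism groups of a point in degrees $1$, $2$ and $3$ are finite, so the Atiyah--Hirzebruch spectral sequence shows that $\Omega_3^{\mathrm{spin}}(B\Gamma_R)$ is a torsion group. Fix an integer $\nu\geq1$ and a spin $4$-manifold $Z_R$ over $B\Gamma_R$ whose boundary is $\nu$ copies of $M_R\to B\Gamma_R$.

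\begin{prop}\label{prop:obstruction}
There is a constant $C$, depending only on the choices just made, with the following property. Let $J$ and $J'$ be knots, and let $Z$ and $Z'$ be spin $4$-manifolds with spin boundaries $M_J^p$ and $M_{J'}^p$. Suppose that
\[ L=n\bigl(R(J)\cs-R(J')\bigr)\cs A \]
has $g_4(L)<n/2$, for some $n\geq1$ and some knot $A$ with $\lambda\nmid\Delta_A$. Then
\[ \ex(Z)\leq C\bigl(1+b_2(Z')\bigr)\qquad\text{or}\qquad\ex(Z')\leq C. \]
\end{prop}

\begin{proof}
Replacing $n$ by $2n$ and $A$ by $A\cs A$, we may assume that $L$ has Arf invariant zero. Put $g=g_4(L)$. By Lemma~\ref{lem:exterior}, $M_L$ bounds a connected spin manifold $X$ such that $H_1(M_L)\to H_1(X)$ is an isomorphism and $b_2(X)=2g$ over every field.

\medskip
\noindent\textit{Step 1: a metabelian quotient of $\pi_1(X)$.}
The module $\cala(L)$ is the direct sum of the Alexander modules of the $2n+1$ summands of $L$. Let $B$ be the quotient of $H_1(X;\Lambda)$ by the image of $\cala(A)$. Let $S_+\subset B$ be the image of the modules of the $n$ summands $R(J)$, let $S_-\subset B$ be the image of those of the $n$ summands $-R(J')$, and put $S=S_++S_-$.

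Let $f$ be the largest divisor of $\Delta_R$ which is a product of powers of $\lambda$ and $\lambda^*$, and let $\delta$ be its degree. Since $f$ is symmetric and $f(1)=\pm1$, we have $\delta\geq2$. Since $\Delta_A$ is symmetric, it is prime to $f$. So the $f$-primary part of $\cala(L)\otimes\bbq$ lies in the summands other than $A$, has dimension $2n\delta$, and is annihilated by $f$. By Lemma~\ref{lem:half}, its image in $H_1(X;\Lambda)\otimes\bbq$ has dimension at least $(n-g)\delta>n$. This image meets the image of $\cala(A)\otimes\bbq$ trivially. Hence $\dim_\bbq S\otimes\bbq>n$. As $S\otimes\bbz_{(p)}$ is finitely generated over $\bbz_{(p)}$, it follows that
\[ \dim_{\bbf_p}S/pS>n. \]

By the Artin--Rees lemma there is an $e$ with $p^eB\cap S\subset pS$. Set $H_0=B/(p^eB+pS)$. The image of $S$ in $H_0$ is then isomorphic to $S/pS$. Since $H_1(X)\cong\bbz$, multiplication by $t-1$ is onto on the finitely generated module $H_1(X;\Lambda)$. It follows that $B/pB$ is a torsion $\bbf_p[t^{\pm1}]$-module, so it is finite. Thus $H_0$ is a finite $p$-group. We define a module $H$ according to two cases.
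\begin{itemize}
\item \textit{Case 1.} If the image of $S_+$ in $H_0$ has dimension greater than $n/2$, let $H=H_0$.
\item \textit{Case 2.} Otherwise let $H$ be the quotient of $H_0$ by the image of $S_+$. The image of $S_-$ in $H$ then has dimension greater than $n/2$.
\end{itemize}
In either case $t-1$ acts invertibly on $H$. Put $\Gamma=H\rtimes\bbz$ and consider
\[ \phi\colon\pi_1(X)\longrightarrow H_1(X;\Lambda)\rtimes\bbz\longrightarrow\Gamma. \]

Each summand of $L$ other than $A$ contains $r$ curves $\eta_s$. Each of these is sent by $\phi$ to an element of $H$ of order $1$ or $p$, and we call it \textit{active} if the order is $p$. Let $a$ and $a'$ be the total numbers of active curves in the summands $R(J)$ and $-R(J')$ respectively, so that $a,a'\leq rn$. The module of any one of these summands has image of dimension at most $d$ in $H$, and this image is zero unless the summand contains an active curve. Therefore
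\begin{equation}\label{eq:cases}
a>\frac{n}{2d}\ \text{ in Case 1},\qquad\qquad a=0\ \text{ and }\ a'>\frac n{2d}\ \text{ in Case 2}.
\end{equation}

\medskip
\noindent\textit{Step 2: splitting the boundary.}
Suppose that a boundary component $Y$ of a $4$-manifold contains a knot exterior $E_K$. Attach a $2$-handle along a longitude in $\partial E_K$, with the framing given by this torus. The new boundary component is $M_K\cs Y'$, where $Y'$ is obtained from $Y$ by replacing $E_K$ with the exterior of the unknot. A $3$-handle then turns it into $M_K\sqcup Y'$. Any spin structure extends over these handles, because the longitude bounds a Seifert surface which induces the same framing. Any homomorphism to $\Gamma$ also extends, because the longitude lies in the second derived subgroup of $\pi_1(E_K)$.

Starting from $X$, apply this operation first to the exteriors of the $2n$ summands of $L$ other than $A$, and then to the $r$ companion exteriors in each of them. We obtain a spin manifold $V$ over $B\Gamma$ with
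\[ \partial V=M_A\ \sqcup\ nM_R\ \sqcup\ n(-M_R)\ \sqcup\ rn\,M_J\ \sqcup\ rn(-M_{J'}) \]
and $b_2(V;\bbf_p)\leq 2g+2n+2rn\leq(3+2r)n$. In each boundary component, a zero-framed meridian is represented by a curve of $E_L$ which is a zero-framed unknot in $S^3$. So all the boundary components carry their standard spin structures.

On each copy of $\pm M_R$, the homomorphism $\phi$ sends the commutator subgroup into the abelian group $H$. It sends the generators $\eta_s$ of $\cala(R)$ to elements of order dividing $p$. Hence it factors through some homomorphism $\Gamma_R\to\Gamma$. Take $\nu$ disjoint copies of $V$. For each of the $2n$ components $\pm M_R$ of $\partial V$, cap off its $\nu$ copies with $\mp Z_R$. The result is a spin manifold $W$ over $B\Gamma$ with
\[ \partial W=\nu M_A\ \sqcup\ \nu rn\,M_J\ \sqcup\ \nu rn(-M_{J'}). \]
By~\eqref{eq:MV}, $b_2(W;\bbf_p)\leq C_1\nu n$, where $C_1=5+2r+2b_2(Z_R;\bbf_p)$.

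\medskip
\noindent\textit{Step 3: removing $A$.}
Let $m$ be a positive multiple of the order of $t$ on $H$, and put $G=H\rtimes\bbz/m$. Let $\widetilde W$ be the $G$-cover of $W$ induced by $\Gamma\to G$. Let $\widetilde W_0$ be the $G$-cover induced by the composite $\Gamma\to\bbz\to\Gamma\to G$, in which the first two maps are projection to and inclusion of the second factor. By Lemma~\ref{lem:betti}, once $m$ is large enough we have
\[ b_2(\widetilde W),\ b_2(\widetilde W_0)\ \leq\ (C_1+1)\,\nu n|G|, \]
and the preimage of $\nu M_A$ in either cover has $b_1\leq2\nu|G|$. Fix such an $m$.

The module $\cala(A)$ maps to zero in $H$. So on $\pi_1(M_A)$ the homomorphism $\phi$ factors through $H_1(M_A)$, and it sends a meridian to an element $(h,1)$. This element is conjugate to $(0,1)$, because $t-1$ is invertible on $H$. Consequently the preimages of $\nu M_A$ in $\widetilde W$ and in $\widetilde W_0$ are isomorphic spin manifolds: each consists of $\nu|H|$ copies of the $m$-fold cyclic cover of $M_A$. Glue $\widetilde W$ to $-\widetilde W_0$ along them.

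Now consider a component $M_J$ or $-M_{J'}$ of $\partial W$. Its fundamental group is normally generated by the corresponding curve $\eta_s$, so $\phi$ maps it into $H$, and therefore onto the cyclic group generated by $\phi(\eta_s)$. If $\eta_s$ is active, the preimage of this component in $\widetilde W$ consists of $|G|/p$ copies of $M_J^p$ or $-M_{J'}^p$. If it is not, the preimage consists of $|G|$ copies of the component itself. The latter description always holds in $\widetilde W_0$.

Altogether there are at most $4\nu rn|G|$ of these trivial copies. Cap off each of them with the trace of the zero surgery, which by~\eqref{eq:MV} adds at most $2$ to $b_2$. We arrive at a spin manifold $U$ such that, with $N=\nu|G|/p$,
\begin{equation}\label{eq:U}
\partial U=aN\,M_J^p\ \sqcup\ a'N(-M_{J'}^p)\qquad\text{and}\qquad b_2(U)\leq C_2\,p\,nN.
\end{equation}
Here $C_2=2(C_1+1)+2+8r$.

\medskip
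\noindent\textit{Step 4: the $10/8$ inequality.}
The disjoint union of $\ell$ copies of a manifold has $\ell$ times its excess. In Case 1, cap off the components $-M^p_{J'}$ of $\partial U$ with copies of $Z'$. Then apply~\eqref{eq:excess} to the resulting manifold and $aN$ copies of $Z$. This gives
\[ aN\ex(Z)\leq\tfrac94\Bigl(C_2\,p\,nN+rnN\bigl(b_2(Z')+1\bigr)\Bigr)+aN. \]
Dividing by $aN$ and using~\eqref{eq:cases}, we get $\ex(Z)\leq C(1+b_2(Z'))$, where
\[ C=1+\tfrac92\,d\,(pC_2+r). \]
In Case 2 we have $a=0$, so we may apply~\eqref{eq:excess} directly to $-U$ and $a'N$ copies of $Z'$. This gives $a'N\ex(Z')\leq\frac94C_2\,p\,nN+a'N$, and hence $\ex(Z')\leq C$.
\end{proof}

We can now prove Theorem~\ref{thm:genus}. Using Lemma~\ref{lem:filling}, choose inductively knots $J_1,J_2,\dots$ of Alexander polynomial one, and spin manifolds $Z_j$ with $\partial Z_j=M^p_{J_j}$, so that
\[ \ex(Z_1)>C\qquad\text{and}\qquad\ex(Z_j)>C\bigl(1+b_2(Z_i)\bigr)\ \text{ for all }i<j. \]
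Put $K_i=R(J_i)$. We saw in Section~\ref{sec:knots} that $K_i$ is topologically concordant to $R$ and shares a Seifert matrix with it. If $i<j$, both conclusions of Proposition~\ref{prop:obstruction} fail for $Z=Z_j$ and $Z'=Z_i$. Hence $g_4(n(K_j\cs-K_i)\cs A)\geq n/2$. The case $i>j$ follows by taking inverses in $\calc$.

For the first consequence, define
\[ \|x\|=\lim_{n\to\infty}\frac1n\min\{\,g_4(nx\cs A):\lambda\nmid\Delta_A\,\}\qquad\text{for }x\in\calt. \]
The minimum is a subadditive function of $nx$, so the limit exists and induces a seminorm on $(\calt/\calt^\lambda)\otimes\bbq$. The classes $x_i=[K_i\cs-R]$ satisfy $\|x_i\|\leq r$, since $K_i$ and $R$ have Seifert surfaces of genus $r/2$. We have just shown that $\|x_j-x_i\|\geq1/2$ for $i\neq j$.

Suppose that the $x_i$ spanned a finite-dimensional space. Extend the seminorm by continuity to its real completion and divide out the vectors of length zero. We would obtain a bounded sequence with no convergent subsequence in a finite-dimensional normed space, which is impossible. So the $x_i$ generate a subgroup of infinite rank.

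For the second consequence, take any $R$ with $\Delta_R\neq1$ and consider the topologically slice knot $K=2g(K_2\cs-K_1)$. If $K$ has a cobordism of genus $h$ to a knot $A$ with $\Delta_A=1$, then $h\geq g_4(K\cs-A)\geq g$. This completes the proof of Theorem~\ref{thm:genus}.

Finally, let $\lambda$ be irreducible with $\lambda(1)=\pm1$. By Seifert's realization theorem~\cite{Sei} there is a knot $R$ with $\Delta_R=\lambda\lambda^*$. The knots $K_i\cs-R$ then have Alexander polynomial $(\lambda\lambda^*)^2$, so they lie in $\calt_\lambda$. They generate a subgroup of infinite rank in $\calt/\calt^\lambda$, and Theorem~\ref{thm:primary} follows.

\section{Appendix on surface exteriors}\label{app:exterior}

The two lemmas below are variants of standard facts (compare~\cite{Cha08,CMP}). We prove them in the form used above.

\begin{lem}\label{lem:exterior}
Suppose that a knot $L$ has Arf invariant zero and bounds a connected surface $F\subset B^4$ of genus $g$. Then $M_L$, with its standard spin structure, bounds a connected spin manifold $X$ such that $H_1(M_L)\to H_1(X)$ is an isomorphism and $b_2(X)=2g$ over every field.
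\end{lem}

\begin{proof}
Let $X_0$ be the exterior of $F$, with the spin structure of $B^4$. Then $H_1(X_0)\cong\bbz$ is generated by a meridian, and $\chi(X_0)=2g$. Write $\partial X_0=E_L\cup(F\times S^1)$, choosing the trivialization so that $H_1(F\times\{1\})\to H_1(X_0)$ is zero.

The projection $F\times S^1\to S^1$ extends over $X_0$. The preimage of a regular value is a spin $3$-manifold whose boundary is the union of a copy of $F$ and a Seifert surface for $L$. Hence the spin structure on $F$ has the same Arf invariant as $L$, namely zero. It therefore extends over a handlebody $Q$ with $\partial Q=F\cup D^2$.

Let $X=X_0\cup_{F\times S^1}(Q\times S^1)$. Every spin structure on $F\times S^1$ is a product, so the spin structure of $X_0$ extends over $X$. The boundary of $X$ is $M_L$, and its spin structure agrees on $E_L$ with that of $S^3$. Since $H_1(F)\to H_1(Q)$ is onto, $H_1(X)\cong\bbz$ is generated by a meridian. Over any field it follows that $b_1(X)=1$ and, by duality, $b_3(X)=0$. Thus $b_2(X)=\chi(X)=2g$.
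\end{proof}

\begin{lem}\label{lem:half}
Let $X$ be as in Lemma~\ref{lem:exterior}, and let $f\in\bbq[t^{\pm1}]$ be a symmetric polynomial of degree $\delta$. Let $D$ be the sum of the primary parts of $H_1(M_L;\bbq[t^{\pm1}])$ at the irreducible factors of $f$, and suppose that $fD=0$. Then the image of $D$ in $H_1(X;\bbq[t^{\pm1}])$ has dimension at least $\frac12\dim_\bbq D-g\delta$.
\end{lem}

\begin{proof}
All homology has coefficients in the principal ideal domain $\bbq[t^{\pm1}]$. Let $P$ be the kernel of $i_*\colon H_1(M_L)\to H_1(X)$, which is the image of $\partial\colon H_2(X,M_L)\to H_1(M_L)$. Let $P_0\subset P$ be the image of the torsion submodule of $H_2(X,M_L)$.

The homology of $M_L$ is torsion, so $H_2(X,M_L)$ has the same rank as $H_2(X)$. By the universal coefficient theorem this rank is at most $b_2(X)=2g$. Hence $P/P_0$ is generated by $2g$ elements. The same is true of its $f$-primary part $(P\cap D)/(P_0\cap D)$, which is annihilated by $f$. So
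\[ \dim(P\cap D)-\dim(P_0\cap D)\leq2g\delta. \]

For a torsion class $x\in H_2(X,M_L)$ and any $y\in H_1(M_L)$, the Blanchfield pairing $\Bl(\partial x,y)$ equals, up to sign, the linking pairing of $x$ with $i_*y$ in $X$ (see the proof of~\cite[Theorem 4.4]{COT03}). Therefore $\Bl(P_0,P)=0$. Since $f$ is symmetric, $\Bl$ is nonsingular on $D$, and so
\[ \dim(P\cap D)+\dim(P_0\cap D)\leq\dim D. \]
Adding the two inequalities gives $\dim(P\cap D)\leq\frac12\dim D+g\delta$.
\end{proof}

\section{Appendix on Betti numbers of finite covers}\label{app:betti}

The degree of the covers in Section~\ref{sec:proof} need not be a prime power, so their homology is not bounded by that of the base times the degree. The next lemma shows that the error stays bounded as $m$ grows. This is why we take $m$ large, and it is what allows us to treat polynomials such as $\Phi_{30}$.

\begin{lem}\label{lem:betti}
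Let $H$ be a $\Lambda$-module which is a finite $p$-group, and let $Y$ be a compact manifold with a map to $B(H\rtimes\bbz)$. For each positive multiple $m$ of the order of $t$ on $H$, put $G=H\rtimes\bbz/m$ and let $Y_G$ be the induced $G$-cover of $Y$. There is a constant $c$, independent of $m$, such that for all $j$
\[ b_j(Y_G)\leq|G|\,b_j(Y;\bbf_p)+c. \]
\end{lem}

\begin{proof}
Let $Y_m$ be the induced $\bbz/m$-cover of $Y$, so that $Y_G\to Y_m$ is a regular $H$-cover. As $H$ is a $p$-group, $\bbf_p[H]$ has a composition series with $|H|$ factors, each a trivial module. The associated long exact sequences give
\[ b_j(Y_G)\leq b_j(Y_G;\bbf_p)\leq|H|\,b_j(Y_m;\bbf_p). \]
Write $H_j(Y;\bbf_p[t^{\pm1}])$ as the sum of a free module of rank $\rho_j$ and a finite module $T_j$. Apply the universal coefficient theorem to the quotients of $\bbf_p[t^{\pm1}]$ by $t-1$ and by $t^m-1$. The first gives $\rho_j\leq b_j(Y;\bbf_p)$, and the second gives
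\[ b_j(Y_m;\bbf_p)\leq m\rho_j+\dim T_j+\dim T_{j-1}. \]
Since $|G|=m|H|$, we may take $c=|H|\sum_j\dim T_j$.
\end{proof}

\end{document}
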